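\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[french,english]{babel}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{theo}{Th\'eor\`eme}
\newtheorem{remarque}{\it Remark}
\title{Discrete and faithful specializations of the Lawrence-Krammer
representation of the braid group on five strands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Let $0<q<1$. We prove that for every sufficiently small
real $t>0$, algebraic or not, the Lawrence-Krammer representation of
$B_5$ is faithful and preserves a properly convex cone. After
rescaling, it embeds $B_5$ modulo its centre as a discrete and
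undistorted subgroup of $GL_{10}(\R)$. It follows that the mapping
class group of a closed surface of genus $g\geq2$ is an undistorted
subgroup of a real linear group exactly when $g=2$. We do not settle
the case of six or more strands.

\begin{center}{\bf R\'esum\'e}\end{center}
\noindent Pour $0<q<1$ et tout r\'eel $t>0$ assez petit, la
repr\'esentation de Lawrence-Krammer de $B_5$ est fid\`ele, et son
image projective est discr\`ete et non distordue.
\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}
Levaillant \cite{L} a trouv\'e les param\`etres pour lesquels la
repr\'esentation de Lawrence-Krammer reste irr\'eductible. On cherche
ici des param\`etres pour lesquels elle reste fid\`ele. Les preuves
de Bigelow \cite{BIG} et de Krammer \cite{KR} demandent un
param\`etre transcendant et ne disent pas si l'image est discr\`ete.
Scherich \cite{S} obtient des images discr\`etes, sans contr\^ole du
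noyau.

\begin{theo}
Soit $0<q<1$. Pour tout $t>0$ assez petit, la repr\'esentation de
Lawrence-Krammer de $B_5$ est fid\`ele, pr\'eserve un c\^one convexe
saillant et plonge quasi-isom\'etriquement $B_5$ modulo son centre
dans $PGL_{10}(\R)$.
\end{theo}

\section{The representation}

Fix a real number $0<q<1$ and put $\ep=1-q$. The space $V$ has basis
$y_{ij}=q^ix_{ij}$, $1\leq i<j\leq5$, where the $x_{ij}$ form the
basis of \cite{KR}. For $i<k$ and $j>k+1$, the representation $\rho$
is given by
\begin{align*}
\sigma_ky_{k,k+1}&=tq^2y_{k,k+1},&
\sigma_ky_{ij}&=y_{ij}+t\ep^2y_{k,k+1},\\
\sigma_ky_{ik}&=\ep y_{ik}+qy_{i,k+1},&
\sigma_ky_{i,k+1}&=y_{ik}-tq\ep y_{k,k+1},\\
\sigma_ky_{k+1,j}&=\ep y_{k+1,j}+qy_{kj},&
\sigma_ky_{kj}&=y_{k+1,j}-tq\ep y_{k,k+1}.
\end{align*}
The other basis vectors are fixed by $\sigma_k$. For an interval $D$,
let $V_D$ be spanned by the $y_{ij}$ with $i,j\in D$. The half twist
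$\Delta_D$ acts on $V_D$ as $tq^{|D|}$ times the reversal of $D$
\cite[\S3]{KR}. In particular, every statement below has a mirror
image. Let $\Delta$ be the half twist on all strands and $\ell$ the
exponent sum. Put $\rho'(g)=(tq^5)^{-\ell(g)/10}\rho(g)$, so that
$\rho'(\Delta^2)=1$.

Write $a\preceq b$ if $a^{-1}b$ is positive. This is Garside's
lattice order, and we denote its meet by $\wedge$. The \emph{simple}
braids are those between $1$ and $\Delta$.

At $t=0$ a positive braid $h$ acts by a nonnegative matrix
$\rho_0(h)$, so it acts on supports. For a generator, this action is
the same on vectors and on linear forms. Call a set $S$ of pairs
\emph{split} if $(i,k)\in S$ and $i<j<k$ imply $(i,j)\in S$ or
$(j,k)\in S$. We use the following results of \cite[\S4]{KR}, stated
there for the complements of split sets, and transposed here.
\begin{quote}
Positive braids send split sets to split sets. The positive braids
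that annihilate a nonzero nonnegative linear form with split support
are the $h\succeq s$, for some simple $s\neq1$. If the support is
full, then $s=\Delta$.
\end{quote}
The formulas give $\sigma_k\overline S\subset\overline{\sigma_kS}$,
where the bar denotes transitive closure. The closure of a split set
is split. So these results also hold for sets whose closure is split.

\section{Discreteness and faithfulness}

Let $\Gamma$ be the graph on the cosets $g\langle\Delta\rangle$ in
which $g\langle\Delta\rangle$ is joined to $gs\langle\Delta\rangle$
for $s$ simple. It is quasi-isometric to
$B_5/\langle\Delta^2\rangle$. Let $d(g)$ be the distance from the
base vertex to $g\langle\Delta\rangle$. A representation is
\emph{undistorted} if the logarithm of the norm of the image of an
element is at least a positive multiple of its word length, minus a
constant.

\begin{theorem}
Let $0<q<1$. There is $t_0>0$ such that, for every real $0<t<t_0$,
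the $\ell^1$ operator norm satisfies
$$\|\rho'(g)\|\geq t^{-(d(g)-1)/20}\qquad(g\in B_5).$$
For these $t$, the representation $\rho$ is faithful and preserves a
properly convex cone. Moreover $\rho'$ is a faithful, discrete and
undistorted representation of $B_5/\langle\Delta^2\rangle$.
\end{theorem}

\begin{theorem}
The mapping class group $\Mod(S_2)$ has a faithful, discrete and
undistorted representation in $GL_{64}(\R)$. For $g\geq3$, no finite
dimensional real representation of $\Mod(S_g)$ is undistorted.
\end{theorem}

\begin{theorem}
Specializations of $\rho$ embed $B_5$ in $GL_{10}(\Z[\frac12])$ and
in $GL_{20}(\Z)$.
\end{theorem}

\begin{remarque}
Levaillant \cite{L} determined the parameters at which $\rho$ is
irreducible. Bigelow \cite{BIG} and Krammer \cite{KR} proved generic
faithfulness. Krammer allows $0<q<1$, but needs $t$ transcendental.
Neither proof addresses discreteness. Scherich \cite{S} found
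discrete specializations of braid representations at Salem numbers,
by an argument that leaves the kernel undetermined. The positivity at
$t=0$ used here is Krammer's. Reading the matrices as a random walk
goes back to Jones's bowling ball description of the Burau
representation.
\end{remarque}

Krammer's argument does not pass directly to real $t$, because errors
of size $t$ accumulate along long braids. We list the braids in order
of growth and prove three inequalities by induction along the list.
The braid moves that preserve these inequalities exactly are skipped.
The remaining moves produce a gain that absorbs the errors.

\section{Words and their evolution}

In this section $c$ and $C$ denote positive constants depending only
on $q$.

\subsection*{Words}
A \emph{word} is a string of letters $L,R,o,l,r$ placed on an
interval of $\{1,\dots,5\}$. It begins with $L$, ends with $R$, and
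becomes $L^ao^hR^b$ when the \emph{movers} $l,r$ are deleted. The
letters $o$ are \emph{holes}.

Let $\pi$ be the probability on the letters $R$ proportional to
$1,q,q^2,\dots$ from left to right. If $k$ letters $r$ lie to the
left of position $j$, put $e(j)=q^k\pi(j)$ at a letter $R$,
$e(j)=\ep q^k\sum_{j'>j}\pi(j')$ at a letter $r$, and $e(j)=0$
elsewhere. Define $f$ from $L,l$ by the mirror rule, and set
$$[w]=\sum_{i<j}f(i)e(j)\,y_{ij}.$$
Both $e$ and $f$ have total mass $1$. The matrix $\rho_0(\sigma_k)$
deletes the pair $(k,k+1)$. On the other pairs it moves the right
index by $k\mapsto\ep(k)+q(k+1)$, $k+1\mapsto k$, and the left index
by the mirror rule. The identities below are read off from this.

We can \emph{break} $R$: the vector $[w]$ is a positive combination
of all the words obtained by keeping one $R$, changing the earlier
ones to $r$, and deleting what follows. If $w$ has one $L$ and one
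$R$, then
\begin{equation}\label{split}
[\cdots r\cdots]=q\,[\cdots o\cdots]+c\,[\cdots R],
\end{equation}
where the last word stops at the displayed letter.

To \emph{colour} $k$ holes is to replace each by $l$ or $r$ and to
multiply the vector by $q^{-k}$. For a set $S$ of holes put
$$x=[w],\qquad A_S=(x^{S\to r}-x)/\ep,\qquad B_S=(x^{S\to l}-x)/\ep.$$
By (\ref{split}), $A_S$ is a positive combination of words that end
in $S$ and have no hole in $S$. Likewise the words of $B_S$ begin in
$S$. We write $A^*,B^*$ when $S$ consists of all the holes.

\subsection*{Faces and neutral crossings}
Take a word without movers on an interval $D$. Its \emph{tubes} are
the block of $L$'s, the block of $R$'s, and the blocks of a chosen
division of the holes into intervals. For each pair of tubes, form
the vector of the word that has $L$'s on the first, $R$'s on the
second and holes between them.

Modulo $V'=\bigoplus_TV_T$, the sum being over tubes, this vector is
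fixed by all crossings inside tubes. The element $\prod_T\Delta_T^2$
has eigenvalues $O(t^2)$ on $V'$, and its action on $V/V'$ does not
depend on $t$. Its spectral projection therefore changes our vector
by $O(t)$ into a vector that is exactly fixed by these crossings.
These \emph{lifts} form a basis of the \emph{face} of the word. The
face contains lifts of all colourings of unions of tubes.

A word $w$ with movers comes from $l\cdots l\,L^ao^hR^b\,r\cdots r$
by a positive permutation braid $b_w$. Its face and its lifts are
defined by applying $\rho(b_w)$. The following crossings are
\emph{neutral}:
\begin{itemize}
\item a crossing disjoint from $w$, or the entry of an $l$ on the
left or of an $r$ on the right;
\item a crossing inside a tube, or of two equal movers;
\item a crossing that takes an $l$ to the right or an $r$ to the
left, possibly out of the word.
\end{itemize}
A neutral crossing maps the basis of the face \emph{exactly} to the
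basis of the new face, times $1$ or $q$. For the first two kinds this
follows from the braid relations. For the third it is the definition,
unless the mover leaves the word. A strand that has passed all of $D$
acts on $V_D$ as $\Delta_{D'}\Delta_D^{-1}$ with $|D'|=|D|+1$, which
is $q$ times a shift.

\subsection*{Events}
The other crossings of a word with a hole are \emph{events}. Up to
mirror image they are the following, where $\sigma$ stands for
$\rho_0(\sigma_k)$.
\begin{itemize}
\item \emph{Growth} $rR$. Here
$\sigma[\cdot rR\cdot]=\ep[\cdot rR\cdot]+q[\cdot Rr\cdot]$. We break
$R$ and regroup a fixed portion as the word in which this $r$ has
become an $R$.
\item \emph{Exit} $oR$. We break $R$. The shortest word has lost the
hole.
\item \emph{Passing} $oo$, of holes in different tubes. Here
$\sigma x=x$.
\item \emph{Reversal} $ro$. Here
$\sigma[\cdot ro\cdot]=q[\cdot oo\cdot]+c[\cdot rR]$.
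\item \emph{Birth} $rl$ or $Rl$. Here
$\sigma[w]=c[\cdot oo\cdot]+c'[\cdot rR]+c''[Ll\cdot]$.
\end{itemize}
The words on the right hand sides are the \emph{pieces}. A reversal
$ol$ has a second expansion, which we call \emph{mixing}:
\begin{equation}\label{mix}
\sigma[\cdot ol\cdot]=\ep[\cdot ll\cdot]+\ep q[\cdot oo\cdot]
+q^2[\cdot lo\cdot].
\end{equation}
Suppose that the hole belongs to a set of $h$ holes, all coloured
$l$. The three coloured pieces then carry the fractions
$\ep q,\ep,q^2$ of the coloured vector. Put $\varphi(h)=1-q^{2h}$.
For $1\leq h\leq3$,
\begin{equation}\label{phi}
\ep q\,\varphi(h-1)+\ep\,\varphi(h+1)+q^2\varphi(h)\leq(1-c)\varphi(h).
\end{equation}

All the expansions except (\ref{mix}) have the \emph{support
property}. Given a colouring $U$ of all holes of $w$, each piece has
a colouring of all its holes whose support lies in that of
$\sigma U$. If $U$ uses one colour, the new colouring can use the
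same one. Indeed, two crossed holes may both be coloured $r$ if the
left position carried mass of $e$ in $U$. They may both be coloured
$l$ if the right position carried mass of $f$. In the remaining cases
keep the colours.

\subsection*{Compound events}
Let $p$ denote a hole. We often follow a birth or a reversal for a
few more crossings, and count the whole as one \emph{compound event}.
Type 1 starts from $LprlR$, $LproR$ or $LpRlR$. Type 2 starts from
$LropR$. Their mirror images have the same types.

The first crossing gives a \emph{main piece} $LoooR$ with two new
holes $s,s'$, and a \emph{sibling} ending in $rR$ on these two
strands. A birth also gives $LlR$, which we set aside. Let $j$ be the
strand of the letter $R$ in the main piece. The table records the
order of the four strands to the right of $L$ under further
crossings.
\begin{center}
\begin{tabular}{ll|llll}
&&$\sigma_1$&$\sigma_2$&$\sigma_3$&$\sigma_4$\\\hline
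I&$p\,s\,s'j$&exit&II&success&III\\
II&$s\,p\,s'j$&success&return&V&IV\\
III&$p\,s\,j\,s'$&exit&IV&$\ast$&success\\
IV&$s\,p\,j\,s'$&success&return&exit&success\\
V&$s\,s'p\,j$&success&success&return&exit
\end{tabular}
\end{center}
Type 1 starts in row I and type 2 in row V. \emph{Exit} means that
$p$ leaves the main piece. \emph{Return} means that $s$ or $s'$
crosses $p$ to the right. At $\ast$ we have read
$\sigma_3\sigma_4\sigma_3$. We then read $\sigma_4\sigma_3\sigma_4$
instead, which contains no birth or reversal.

At a \emph{success} the result can be expanded so that each piece
with a hole $s$ or $s'$ is accompanied, with coefficient at least
$c$, by the same word with these holes changed to $r$. In type 1
without passing, the piece $LpRRR$ also has coefficient at least $c$.
Here is the check.
\begin{itemize}
\item If $s,s'$ cross again, the sibling becomes
$\ep[\cdot rR]+q[\cdot R]$. Apply (\ref{split}) twice, from right to
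left.
\item If $s$ leaves on the left from II or V, apply (\ref{split})
once. From IV there is nothing to do.
\item After $\sigma_4$ from III or IV, the required word comes from
the sibling. In row III the sibling is $\ep[LprrR]+q[LprR]$.
Splitting half of the second term by (\ref{split}) supplies $LpR$,
hence also $LpRRR$.
\end{itemize}
The support property still holds for these pieces.

\subsection*{The gain}
Divide the holes into $h\geq1$ \emph{marked} ones and the
\emph{unmarked} ones, placed in different tubes. New holes are
unmarked unless we say otherwise. Write $A,B$ for $A_S,B_S$ with $S$
the set of marked holes. The \emph{ordinary right events} are growth
and exit at $R$, and the compound events without passing that start
to the right of a single marked hole. Ordinary left events are their
mirror images.

At an ordinary right event with pieces $w_i$ and coefficients $c_i$,
the image of $B$ is $\sum c_iB(w_i)$ plus a positive combination of
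words without marked holes. We say that these words are \emph{shed}.
The same holds for $A$ and for colourings of the marked holes. The
vector $A$ does not depend on the position of the right end. So the
$i$-th piece receives at most a fraction $p_i$ of it, where $p_i$ is
the share of that piece in the mass of $e$, and $\sum p_i\leq1$.

For small $\eta>0$ put $\Psi_R=1+\eta(h+\psi)$. If no unmarked hole
lies to the right of all marked ones, let $\psi=0,\eta,\eta+\eta^2$
according as there are three, two or one letters $R$. If there are
$k\geq1$ such holes, let $\psi=\eta+\eta^2+\eta^3+k\eta^4$, and add
$\eta^5$ if there is only one $R$. Define $\Psi_L$ by symmetry.

\begin{lemma}\label{gain}
Evaluate on a linear form that is nonnegative on the words involved.
At an ordinary right event,
$$\sum c_i(\Psi_RA)(w_i)\leq(1-c)\Psi_RA,\qquad
\sum c_i(\Psi_LB)(w_i)\leq\Psi_LB.$$
The same holds for $A_S,B_S$, where $S$ is any class of holes that
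gains no new hole, and other holes may be coloured. Pieces without
marked holes are omitted.
\end{lemma}

\pf The factor $\Psi_L$ does not increase. For $\Psi_R$, a piece with
$p_i\geq c$ is omitted or has a decrease of lower order in $\eta$
than any increase among the other pieces. At a growth it is the piece
with an extra $R$. At an exit it is the shortest piece. In type 1 it
is $LpRRR$. In type 2 it is the piece without unmarked holes. If $p$
exits, all pieces are omitted. \qed

\section{Listing the braids}

Let $\la_1$ be the sum of the coordinates and
$\la_g=\la_1\circ\rho(g)$. With the sup norm, put
$F(g)=\|\la_1\circ\rho'(g)\|$. This is a function on $\Gamma$. From
now on a vector and its value under the current linear form have the
same name.

Fix $C_0$, $M>1$ and $0<\gamma<\frac14$, and put $\delta=(Mt)^\gamma$.
For a face, let $\nu$ be the largest absolute value on its basis, and
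let $\langle z\rangle=|z|+t\nu$. A vertex is \emph{good} if the
following hold for $\la_g$, for each $g$ in the coset, on the lifts
of all words without movers.
\begin{description}
\item[(P)] If there is no hole, then $x\geq0$.
\item[(T)] If the holes form one nonempty tube, then
$x\leq C_0(|A^*|+|B^*|)$.
\item[(K)] Suppose that there are holes and that they form
consecutive tubes $K_1,K_2$, one possibly empty. Let $U$ be the
colouring $K_1\to l$, $K_2\to r$. Then
$$-x\leq\delta\,\langle U\rangle^{1-2\gamma}
\bigl(\langle A^*\rangle\langle B^*\rangle\bigr)^\gamma.$$
\end{description}

Let $v_0$ be the base vertex. Let $v_{k+1}$ minimize $F$ among the
unlisted neighbours of $v_0,\dots,v_k$. The \emph{parent} of $v_k$ is
its first listed neighbour. Let $F_*$ be the value of $F$ at the
first listed vertex that is not good, or $\infty$ if there is none.

We work in a countably saturated nonstandard extension of $\R$. The
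numbers $q,C_0$ are standard, and $t,\delta$ are positive
infinitesimals. We write $a\lesssim b$ or $a=O(b)$ for a bound with a
finite constant, and $a\ll b$ or $a=o(b)$ for one with an
infinitesimal constant. We write $a\asymp b$ if
$a\lesssim b\lesssim a$.

Call $g$ \emph{sound} if the standard part of $\la_g/\|\la_g\|$ is
nonnegative and its support has split closure. By Section 1, standard
braids are sound. Also, if $u$ is sound and $h,u^{-1}a,u^{-1}b$ are
standard positive braids, then
\begin{equation}\label{meet}
\begin{aligned}
\|\la_{uh}\|\asymp\|\la_u\|\ &\Longrightarrow\ uh\text{ is sound},\\
u=a\wedge b\ &\Longrightarrow\
\|\la_u\|\asymp\max(\|\la_a\|,\|\la_b\|).
\end{aligned}
\end{equation}

\begin{lemma}\label{sound}
If all vertices within a fixed distance of $g$ are good, then $g$ is
sound.
\end{lemma}

\pf The vector $y_{ij}$ is $[Lo\cdots oR]$, so (P) and (K) give
nonnegativity. Let $S$ be the support. Suppose that $(i,k)\in S$,
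$i<j<k$, and that neither $(i,j)$ nor $(j,k)$ is in $\overline S$.
Put $L,o,R$ at $i,j,k$. At $i<p<j$ put $l$ if $(i,p)\in\overline S$,
and $r$ otherwise. At $j<p<k$ do the same with $(j,p)$. The supports
of $A^*$ and $B^*$ miss $S$, while that of $x$ meets it. This
contradicts (T) at $gb_w$. Applying this to the link of a chain that
straddles $j$ shows that $\overline S$ is split. \qed

\begin{lemma}\label{list}
Let $N$ be standard. Up to the level $t^{-N}F_*$, the following hold.
The function $F$ is nondecreasing along the list. Listed vertices and
their neighbours are sound. If the parent $p$ of $v$ is not $v_0$,
then $F(p)\leq t^{1/20}F(v)$.
\end{lemma}

\pf Represent the neighbours of a vertex $v$ by braids between
$v\Delta^{-1}$ and $v$. Let $J(v)$ be the internal statement that
$\|\la_{a\wedge b}\|\leq t^{-1/20}\max(\|\la_a\|,\|\la_b\|)$ for all
such $a,b$. It follows from (\ref{meet}) when $v$ and its neighbours
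are sound. If $a,b$ are distinct and not adjacent, then $a\wedge b$
is adjacent to both and has smaller exponent sum. So $J(v)$ gives
\begin{equation}\label{peak}
F(a\wedge b)\leq t^{1/20}\max(F(a),F(b)).
\end{equation}
The neighbours of $v_0$ have $F\gg1$, so the induction starts. Assume
$J(v_i)$ for $i<k$, and put $v=v_k$.

Suppose $F(v)<F(v_{k-1})$. Then $v$ has no neighbour before
$v_{k-1}$. But (\ref{peak}), applied to $v$ and the parent of
$v_{k-1}$, gives one. So $F$ is nondecreasing. Next, $v$ is not
adjacent to its grandparent. Their meet is listed before $v$ by
(\ref{peak}), and this gives the bound on $F(p)$.

Hence a standard number of steps along parents leads from $v$ either
to $v_0$, or to a vertex surrounded by a large ball on which $F<F_*$.
That ball is listed and good. In both cases the vertex reached and
its neighbours are sound.

It remains to pass this property from a parent $p$ to its child,
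which we may call $v$. Let $a$ be a neighbour of $v$ and
$u=a\wedge p$, which is sound. If $\|\la_u\|\asymp\|\la_a\|$, then
$a$ is sound. Otherwise $\|\la_u\|\asymp\|\la_p\|$. If $u\neq p$,
then $F(u)\ll F(p)$, so $u$ is a neighbour of $v$ listed before $p$.
This is impossible. Thus $u=p$, and $a$ is a neighbour of $p$. This
proves $J(v)$. \qed

\medskip
The \emph{region} is the hyperfinite set of listed vertices with
$F\leq t^{-N}F_*$, for a large standard $N$. We enlarge $N$ by a
fixed amount when we pass to nearby vertices.

A \emph{run} is a sequence $g,\ g\sigma_{k_1}^{-1},\
g\sigma_{k_1}^{-1}\sigma_{k_2}^{-1},\dots$ of standard length along
which $\|\la\|\asymp\|\la_g\|$. Along a run
\begin{equation}\label{back}
\la_g(X)=\la_{g\sigma_k^{-1}}(\rho_0(\sigma_k)X)+O(t\|\la_g\|)
\end{equation}
for every finite vector $X$.

Runs lowering $F$ by any prescribed standard power of $t$ exist,
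unless $g$ is at bounded distance from $v_0$. To see this, take a
distant ancestor of $g$. Choose its representative $a$ with
$t\|\la_g\|\lesssim\|\la_a\|\lesssim\|\la_g\|$. By (\ref{meet}), any
descent from $g$ to $a\wedge g$ is a run, and
$F(a\wedge g)\lesssim t^{-1}F(a)$.

A \emph{state} is a braid $g$ together with a word divided into
tubes. Two states are \emph{equivalent} if their words agree after
deleting movers, and their values on the bases of the faces are
positively proportional. Neutral crossings preserve the equivalence
class.

\begin{lemma}\label{gate}
A state in the region with $\nu\neq0$ is equivalent to a state
without movers for which $\nu\asymp\|\la_g\|$. Either this $g$ lies
in a fixed finite ball about $v_0$, independent of $C_0$, or a run of
bounded length from $g$ contains a crossing that is not neutral. In
particular, {\rm(P)} holds throughout the region.
\end{lemma}

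\pf Choose an equivalent state in the region with least $F$, say
$F_1$. Remove its movers by $b_w$, obtaining $g_1$. The element
$z=\Delta_D^{-2}\prod_T\Delta_T^2$ acts on the face by a positive
scalar, and $\ell(z)<0$. By spectral projection, $V$ is a sum of two
summands with bounded projections. On one of them, isomorphic to
$V_D/V'$, the map $t^2z$ and its inverse are bounded. On the other,
which contains $V'$, the map $z$ and its inverse are bounded.

As long as the first summand does not dominate $\la_{g_1z^k}$, each
increase of $k$ lowers $F$ by a fixed power of $t$. Since $F$ cannot
fall below $F_1$, the first summand dominates for some bounded $k$.
At $g=g_1z^k$, a pair joining two different tubes therefore has a
dominant value. By soundness $\nu\asymp\|\la_g\|$. If there is no
hole, then $x>0$.

Finally, a run from $g$ that goes below $F_1$ cannot consist of
neutral crossings. \qed

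\begin{lemma}\label{supp}
Let $g$ be in the region and $\Lambda=\|\la_g\|$. Let
$P=\rho_0(h)[w]$, where $h$ is standard and positive and $w$ has no
hole. Every $y_{ij}$ in the support of $P$ satisfies
$|y_{ij}|\lesssim|P|+t\Lambda$.
\end{lemma}

\pf Break $L$ and $R$, and use (P). We may then assume that
$P=\rho_0(h)y_{k,k+1}$. For $a=gh\sigma_k^{-1}$ the formulas give
$\|\la_a\|\lesssim\Lambda+|P|/t$. By (\ref{meet}) the same bound
holds at $u=g\wedge a$. Write $g=ub$ and $a=ub'$. Then
$bh=b'\sigma_k$, so $\rho_0(b)P=0$. By nonnegativity
$\rho_0(b)y_{ij}=0$. Hence
$|\la_g(y_{ij})|\lesssim t\|\la_u\|$. \qed

\medskip
So far we have used only that $t$ and $\delta$ are infinitesimal. By
saturation, the implied constants in Lemmas \ref{gate} and \ref{supp},
and along the runs, can be bounded in terms of $q$ and $C_0$ alone.
From now on $\gamma$ is standard.

\begin{lemma}\label{weak}
Let $g$ be in the region, and now put
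$\langle z\rangle=|z|+t\|\la_g\|$. For any word, and any colouring
$U$ of all its holes,
$$-x\lesssim\delta\langle U\rangle^{1-2\gamma}
(\langle A^*\rangle\langle B^*\rangle)^\gamma+t\|\la_g\|.$$
The implied constant is uniform over the region.
\end{lemma}

\pf At standard braids we have $x\geq-O(t\|\la_g\|)$. Otherwise
assume $x<0$. Follow a run to a vertex surrounded by a large good
ball, expanding $x$ at each crossing without using (\ref{mix}). The
two constant colourings of $w$ are at most $\ep A^*$ and $\ep B^*$.
Use the support property and Lemma \ref{supp}. Each final piece has
$A^*$, $B^*$ and some colouring bounded by finite multiples of
$\langle A^*\rangle$, $\langle B^*\rangle$ and $\langle U\rangle$.
Remove its movers and sort its colours by a permutation braid, and
apply (K) or (P). The constant is uniform because the region is
hyperfinite. \qed

\section{The two inequalities}

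Suppose that some listed vertex is not good. By Lemma \ref{gate}, the
first such vertex violates (T) or (K). We expand the offending state
into a tree, as follows.

Apply Lemma \ref{gate}, and rescale the form so that the values on
the face are unchanged. Follow the run by (\ref{back}), replacing the
word by its pieces at each event. Take the run long enough to finish
a compound event. Once $F$ has dropped below its starting value,
apply Lemma \ref{gate} again to each piece separately. We thus remain
in the region. A branch ends if it reaches the fixed ball about
$v_0$. There $x\geq-O(t\nu)$, and the leading term of the form is
nonnegative with split support.

For standard $m$, the tree with at most $m$ events on each branch is
finite. So $x$ is the weighted sum of the values at its leaves, up to
$O(t\nu)$, where $\nu$ is taken at the root. The \emph{mass} of a
quantity on a set of branches is its weighted sum there. If a
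nonnegative quantity never gains mass, it defines a subprobability on
the branches. We combine bounds on masses by H\"older's inequality.

\begin{prop}\label{T}
If $C_0$ is large enough in terms of $q$, and $M$ is standard, then
{\rm(T)} cannot fail at the first vertex that is not good.
\end{prop}

\pf Normalize $\nu=1$ and take standard parts. All coordinates are
then nonnegative. So inequalities between vectors give inequalities
between values, with constants independent of $C_0$.

Say that an unmarked hole is \emph{on the right} if a marked hole
lies to its left. Let $b=B_S$, where $S$ is the set of these holes.
The \emph{right level} $k$ counts the type 1 compound events started
on the right. It is reset to $0$ when $S$ is empty, and after a type
2 event on the right.

At a birth, at a type 2 event on the right, or when a hole arrives
from the left, the new part of $b$ is at most $C$ times what $B$
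sheds. At a type 1 reversal, $b$ is multiplied by at most $C$. Put
$\hat B=B+C^{-k-1}b$, and define $a$ and $\hat A$ by symmetry. Then
$\hat A,\hat B$ satisfy Lemma \ref{gain}.

We prove $x\leq C_h(\hat A+\hat B)$ for all states and all initial
levels, by descending induction on the number $h\leq3$ of marked
holes. An unmarked hole that passes a marked one to the left is
\emph{early} if the right level is at most $k_0$, and \emph{late}
otherwise. Use the mirror definition for the other direction. Stop a
branch in the following cases.
\begin{itemize}
\item There is an early passing, or a reversal at a marked hole. Mark
the holes involved. This multiplies $\hat A+\hat B$ by a constant
depending on $k_0$, and the induction applies. The short piece of a
reversal has $x\leq C(A+B)$.
\item The piece has lost a marked hole. Either its $x$ is at most $C$
times what $A$ or $B$ sheds, or it comes from an exit. At a right
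exit its weighted $x$ is at most $CA$, and stopping it removes a
fixed fraction of the mass of $A$.
\item The branch reaches the ball about $v_0$. There
$x\leq C(A+B)$, because the supports are split and only finitely many
forms occur.
\end{itemize}

A late passing to the left multiplies $\hat A$ by at most $C$, and
does not increase $\hat B$. We must pay for these losses. In the
subprobability given by $x$, each type 1 event stops the branch or
resets its level with probability at least $c$. So the successive
climbs of a level are dominated by independent geometric variables.

Given $\theta>0$, the strong law of large numbers now gives $k_0,K$
with the following property. Outside a set of $x$-mass $x/4$, the
number of late passings from each side never exceeds $K$ plus
$\theta$ times the number of type 1 events on that side. Discard a
branch when this fails. Discard it also if a level rises by more than
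$\sqrt m$, which costs at most $x/4$ for large $m$.

Weight $\hat A$ by $1-\eta$ on words with three letters $R$. Apart
from late passings its mass does not increase, since the next event
at such a word is an exit. It decreases by a fixed factor at each
type 1 event on the right without passing. For $\theta$ small this
pays for the late passings. The same holds for $\hat B$. Hence the
total masses of $\hat A,\hat B$ that are shed, stopped or still
running are at most $C(\hat A+\hat B)$. The stopped branches
therefore contribute at most $C(\hat A+\hat B)$ to $x$.

On the branches still running after $m$ events, Lemma \ref{gain}
shows that $(\hat A\hat B)^{1/2}$ has mass $O(e^{-cm})$. Consider a
leaf with $\hat A\leq\hat B$, the other case being symmetric. Colour
its left unmarked holes $r$ and remove the movers. This does not
decrease $x$. It replaces $A$ by some
$A'\leq C^{O(\sqrt m)}\hat A$.

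Let $\beta$ be the simple braid that exchanges the tube of $L$'s with
the marked tube, and put $\la'=\la\circ\rho(\beta)^{-1}$. For each
basis vector $y$, the leading term of $t\rho(\beta)^{-1}y$ is
nonnegative and is killed by $\rho_0(\beta)$. It is thus supported on
pairs joining these two tubes. By Lemma \ref{supp},
$\|\la'\|\lesssim1+A'/t$.

Consider the word for $\la'$ in which the two tubes have exchanged
roles. Up to $O(A')$, its value is $c_1B-c_2x$, with $c_1,c_2>0$
depending only on $q$. Its colouring by $l$ is $O(B+b+A')$, and its
$B^*$ is $O(x+b+A')$. Since $\delta=(Mt)^\gamma$, Lemma \ref{weak}
gives
$$x\leq CB+O(A')+O\bigl((MA')^\gamma(x+B+b+A')^{1-\gamma}\bigr).$$
By H\"older's inequality, the mass of the last two terms tends to $0$
as $m\to\infty$. This completes the induction.

At the root all holes are marked, so $x\leq C(A+B)+o(\nu)$. Since
$\nu\asymp|x|+A+B$, this proves (T) for $C_0>2C$. \qed

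\begin{prop}\label{K}
Fix $C_0$. If $\gamma$ is small enough, $M$ is infinite and $Mt$ is
infinitesimal, then {\rm(K)} cannot fail at the first vertex that is
not good.
\end{prop}

\pf Let $n=-x>0$ at the root, and denote the other values there by
$U_0,A_0,B_0,\nu_0$. By (P), $n\lesssim\min(A_0,B_0)+t\nu_0$. So one
of $U_0,A_0,B_0$ is comparable to $\nu_0$. The failure of (K) gives
$n\gtrsim M^\gamma t\nu_0$. Thus all errors $O(t\nu_0)$ are $o(n)$.

Replace $U$ by a constant colouring if that is smaller. With Lemma
\ref{supp} we get
\begin{equation}\label{root}
n\lesssim U_0\lesssim A_0,B_0,\qquad
\delta\,U_0^{1-2\gamma}(A_0B_0)^\gamma\lesssim n.
\end{equation}
Call a state \emph{negligible} if $x\geq-o(n)$. We show that the root
is negligible, which is absurd. Negligible pieces are discarded. Each
quantity is measured against its size at the root, and infinitesimal
relative errors are omitted.

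\medskip\noindent\textbf{Case 1: $U_0\asymp n$ and $A_0,B_0\gg n$.}
Mark all the holes. All pieces will have $U=O(n)$. By Lemma
\ref{weak} and (\ref{root}), a word is negligible if one of its
constant colourings is $O(n)$. This applies to $x^{K_2\to r}$ and to
$x^{K_1\to l}$. Put
$$a=(U-x^{K_1\to l})/\ep,\qquad b=(U-x^{K_2\to r})/\ep.$$
These are positive combinations of words without holes, and they are
$O(n)$. Since $A_{K_2}\leq a$ and $B_{K_1}\leq b$, we have
$-x\leq\ep\sqrt{ab}+o(n)$.

By the support property, a constant colouring becomes $O(n)$ at a
reversal $ro$ in $K_1$, at a reversal $ol$ in $K_2$, and when a hole
of $K_2$ passes a hole of $K_1$ to the right. The same is true when
$K_1$ or $K_2$ becomes empty. These pieces are negligible.

At the other reversals use mixing. Mixing in $K_1$ preserves the mass
of $b$. By (\ref{phi}) it lowers that of $\varphi(|K_1|)a$. Hence the
mass of
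$$\bigl(\varphi(|K_1|)\Psi_R\,a\cdot\varphi(|K_2|)\Psi_L\,b\bigr)^{1/2}$$
decreases by a fixed factor at each mixing and each ordinary event.
The remaining passings do not increase it, and at most two of them
occur in succession. Let $m\to\infty$.

\medskip\noindent\textbf{Case 2: $B_0\asymp n$, or symmetrically
$A_0\asymp n$.}
By Lemma \ref{weak}, $A_0\gg n$. Initially all holes are marked. Put
$U=x+\ep B$ and $H=U+B$, and let $U^*$ be the colouring of all holes
by $l$. Discard a piece as soon as $x\geq0$, even inside a compound
event.

At a reversal $ol$ of a marked hole use mixing, and mark the new
holes. Unmark a marked hole when it undergoes a reversal $ro$, or
when an unmarked hole passes it to the right. Treat births, and
reversals at unmarked holes, as compound events.

By the support property and Lemma \ref{supp}, the value of $U$
remains $O(n)$ when the unmarked holes are all coloured $l$, or all
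coloured $r$. By Lemma \ref{weak}, the words of $U$ and $B$, and
those they shed, are then at least $-o(n)$. So pieces without marked
holes are negligible, $H$ defines a subprobability, and
$-x\leq H+o(n)$. The words of $A$ are at least $-o(A_0)$ by
soundness.

A \emph{spell} begins with a birth or an unmarking. It ends when no
unmarked hole remains, or at the next unmarking. Its level $k$ counts
its compound events. Let $A^+$ be the sum of the values on those
basis vectors of the face whose right tube consists of holes. Thus
$A^*,\nu\lesssim A^++n$. Call an event \emph{costly} if it involves a
mixing, a passing or an unmarking, or if a marked hole exits while an
unmarked one is present.

At the start of a spell, Lemma \ref{supp} gives $U^*\lesssim U$ and
$B^*\lesssim B$, with the right hand sides taken just before the
event. Here we use $U\leq\ep B$. At a birth also $A^+\lesssim A$.
Within a spell, $U^*$ and $B^*$ evolve like $U$ and $B$, except for a
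bounded factor at each compound event. The same holds for $A^+$ and
$A$ outside costly events. At a costly event $A$ and $A^+$ become
$O(\nu)$. For a large constant $C$ define
$$\hat U=U+\frac{U^*}{mC^k},\qquad \hat B=B+\frac{B^*}{mC^k},\qquad
\hat A=A+\frac{A^+}{mC^k}.$$
Up to a factor $1+O(1/m)$ for each event, $\hat U$ never gains mass
and satisfies (\ref{phi}) at a mixing, while $\hat A,\hat B$ satisfy
Lemma \ref{gain}. If $k\leq\log^2m$, then $U^*,B^*,A^+$ are at most
$E=\exp(O(\log^2m))$ times $\hat U,\hat B,\hat A$. A costly event
then loses at most a factor $E$.

We remove three sets of branches. The contribution of each to $-x$,
divided by $n$, tends to $0$ as $m\to\infty$.

(i) \emph{Some level exceeds $\log^2m$.} Each compound event ends the
spell with probability at least $c$, with one exception. This is a
type 2 event started on the right that ends in a return. There Lemma
\ref{supp} bounds $H$ by a multiple of the word $LlR$ just shed. So
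the expected number of exceptions is bounded. The probability of (i)
therefore tends to $0$.

(ii) \emph{There are more than $m/\log^6m$ mixings, and {\rm(i)} does
not occur.} By Lemma \ref{supp}, $-x\lesssim U^*\leq E\hat U$. By
(\ref{phi}), $\hat U$ has mass $O(n\exp(-cm/\log^6m))$ on these
branches.

(iii) \emph{More than $m/\log^6m$ spells begin with a birth on the
right and contain a passing before any mixing.} At the first passing,
the support of $B$ lies in that of the image of $B_S$, where $S$ is
the set of unmarked holes. So $H\lesssim B_S$ by Lemma \ref{supp}. At
level $k$, the mass of $B_S$ is at most $C^k$ times what $H$ shed at
the birth. The expected number of such spells with
$k\leq\sqrt{\log m}$ is thus $O(C^{\sqrt{\log m}})$. As in (i), the
expected number of spells reaching a higher level is
$O(m(1-c)^{\sqrt{\log m}})$. Markov's inequality applies.

The number of unmarkings and marked exits is at most three more than
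the number of mixings. So each remaining branch has $O(m/\log^4m)$
costly events, which together lose $\exp(O(m/\log^2m))$. All its
other events are ordinary. On these branches $(\hat A\hat B)^{1/2}$
has mass at most $e^{-cm}(A_0n)^{1/2}$ for large $m$. By Lemma
\ref{weak} and (\ref{root}), they contribute $O(Ee^{-2\gamma cm}n)$.
So the root is negligible.

\medskip\noindent\textbf{Case 3: $U_0\gg n$.}
Call a state \emph{admissible} if $x=O(n)$, $A^*=O(A_0)$,
$B^*=O(B_0)$, and some colouring of all its holes is $O(U_0)$. Pieces
of admissible states inherit the last three bounds by the support
property. They are then at least $-O(n)$ by Lemma \ref{weak}. Their
sum is $O(n)$, so they are admissible.

An admissible state is negligible if some colouring of all its holes
is $O(n)$. Moreover, at a reversal $ro$ of a hole $k$, the image of
$A_k$ is a multiple of the short piece. Hence
\begin{equation}\label{small}
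A_k=O(n)\ \text{ at a reversal }ro,\qquad
B_k=O(n)\ \text{ at a reversal }ol.
\end{equation}
We prove in four steps that admissible states are negligible. Each
step includes its mirror image. In each we give a quantity $Q$ with
$-x\lesssim\delta Q+o(n)$ whose mass tends to $0$. Write
$\Pi=(\Psi_RA\cdot\Psi_LB)^\gamma$.

\smallskip
(a) \emph{States with one marked hole $p$.} We allow a set $S$ of
unmarked holes on the right, provided that
$$B_S=O(n),\qquad A_S=O(n'),\quad\text{where }
n'=n(\nu_0/B_0)^\gamma\ll A_0.$$
We impose the mirror condition on the left. We also require the
colourings of the unmarked holes in $A$ and $B$ to be $O(A_0)$ and
$O(B_0)$. This last requirement persists by the support property.
With Lemma \ref{weak}, it gives the nonnegativity needed in Lemma
\ref{gain}.

The bound on $B_S$ persists by Lemma \ref{supp}. After a type 1
success $A_S=O(n)$, since it is a difference of multiples of two
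pieces. At a type 2 event the old $A_S$ becomes a multiple of $LprR$.
Split this word by (\ref{split}). Both terms are at least $-O(n')$ by
Lemma \ref{weak}, since their $B^*$ is $O(\nu_0)$. So both are
$O(n')$, and so is the new $A_S$. Other ordinary events preserve both
bounds.

Colour the unmarked holes $l$ on the right and $r$ on the left. The
better colouring of $p$ then has value $O(\min(A,B)+n)$. At a
reversal of $p$ this is $O(n)$ by (\ref{small}). At a passing it is
$O(n)$ by Lemma \ref{supp}, applied to $B_S$ or its mirror image.
Such pieces are discarded. Inside a compound event this removes a
fixed share of the mass of $e$ or $f$, which gives the gain of Lemma
\ref{gain}. All other events are ordinary. Take
$Q=\min(A,B)^{1-2\gamma}\Pi$.

In the remaining steps all holes are marked. Pieces with one hole are
discarded by (a), so there are no births.

\smallskip
(b) \emph{There is a hole $p$ such that the colouring $x'$ of all
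other holes by $r$ is $O(n)$, and $(x')^{p\to l}=O(U_0)$.} Put
$b=B_p$, and write $b+\ep P$ for the corresponding quantity of $x'$.
Then $P\geq0$, and $b\geq-O(n)$ by Lemma \ref{weak}. Take
$Q=(b+\eta P)^{1-2\gamma}\Pi$.

Ordinary events give a gain, and pieces that lose $p$ are negligible.
When $p$ passes a hole to the right there is no loss. At most two
such passings occur in succession. A passing in the other direction,
or a reversal at $p$, is a reversal for the one-hole word $x'$. By
(\ref{small}) the state is then negligible. At a reversal $ol$ of
another hole $k$, both $A_k$ and $B_k$ are $O(n)$. Unmarking $k$ puts
us in (a).

There remains a reversal $ro$ of another hole, which we follow as a
compound event. After a return, the constant colouring $r$ of the
sibling is $O(n)$. By Lemma \ref{supp}, so is that of each piece. The
same holds after an exit, except from row IV, where only one-hole
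pieces remain. These outcomes are negligible.

After a success, each piece with several holes is accompanied by its
word $x'$, with coefficient at least $c$. So it satisfies the
hypothesis of (b). Its companion is discarded, and carries the mass
$c(b+\ep P)$. For small $\eta$, the mass of $b+\eta P$ therefore
decreases by a fixed factor. By Lemma \ref{supp}, $A$ and $B$ grow at
most by a factor $C_1$ depending on $q$ and $C_0$. For $\gamma$
small, the gain exceeds the loss $C_1^{2\gamma}$.

\smallskip
(c) \emph{A constant colouring is $O(U_0)$.} Put all holes in one
tube, and take $Q=\varphi(h)\min(A,B)^{1-2\gamma}\Pi$. Ordinary
events give a gain. At a reversal we may assume by symmetry that
$A\geq B$. A reversal $ro$ puts us in (b), by (\ref{small}) and the
support property.

At a reversal $ol$ use mixing. Since $x=O(n)$, the quantity $\ep B$
is the colouring by $l$ up to $o(U_0)$. So the mass of $\varphi(h)B$
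decreases by (\ref{phi}). Each piece has $A\leq C_1A(w)$, because
$\nu\lesssim A(w)+n$. In particular it is admissible. Again the gain
exceeds the loss for small $\gamma$.

\smallskip
(d) \emph{The general state, with colouring $U=O(U_0)$.} Take
$Q=U^{1-2\gamma}\Pi$. Ordinary events give a gain. A hole coloured
$l$ can pass one coloured $r$ to the right without loss, at most
twice in succession. At the opposite passing, both holes can be given
either colour, so we are in (c). A reversal puts us in (b) or (c) by
(\ref{small}).

The root is admissible, hence negligible. \qed

\section{Proofs of the theorems}

\noindent\textbf{Proof of Theorem 1.} Choose $C_0$ by Proposition
\ref{T}, and then $\gamma$ by Proposition \ref{K}. Consider the $M$
such that, for all $0<t\leq M^{-2}$, the inequality (K) does not fail
at the first vertex that is not good. They form an internal set
containing every infinite $M$. So this set contains a standard $M$,
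which we fix.

For infinitesimal $t$, Lemma \ref{gate} and Proposition \ref{T} now
show that every listed vertex is good. Thus Lemma \ref{list} applies
to the whole list. It gives $F(v)\geq t^{-(d(v)-1)/20}$, and $F(v)>1$
for $v\neq v_0$. These statements transfer to all small real $t>0$.
Since $\Gamma$ is locally finite, $F$ tends to infinity along the
list. So every neighbour of a listed vertex is eventually listed, and
the list exhausts $\Gamma$. As $\|\rho'(g)\|\geq F(g)$, the
representation $\rho'$ is discrete and undistorted.

We have $\det\rho'=\pm1$. If $\rho(g)$ is a scalar, then $F(g)=1$, so
$g$ is a power of $\Delta$. The formula for $\rho(\Delta)$ gives both
faithfulness statements.

By (P), the closed convex cone spanned by the orbit of $y_{12}$ lies
in $\{\la_1\geq0\}$. By \cite{L}, the representation is irreducible
unless $t\in\{q^{-1},-1,q^{-5},\pm q^{-5/2}\}$. So for small $t>0$
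this invariant cone spans $V$ and contains no line. \qed

\medskip
\noindent\textbf{Proof of Theorem 2.} We apply the construction of
Bigelow and Budney \cite{BB} to $\rho'$. The group
$B_5/\langle\Delta^2\rangle$ has index $6$ in the mapping class group
of the sphere with six punctures. That group is the quotient of
$\Mod(S_2)$ by the hyperelliptic involution. Inducing $\rho'$ gives a
faithful undistorted representation of the quotient, of degree $60$.
Add the action on $H_1(S_2)$, where the involution acts as $-1$.

The second statement combines two known facts. For $g\geq3$, Dehn
twists are quasi-unipotent in every complex representation of
$\Mod(S_g)$ \cite{AS}. The norms of their powers therefore grow
polynomially. But the word lengths of their powers grow linearly
\cite{FLM}. \qed

\medskip
\noindent\textbf{Proof of Theorem 3.} Take $t=q^k$ with $k$ large.
The choice $q=\frac12$ gives the first embedding. The unit
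$q=\frac{\sqrt5-1}2$ gives an embedding in
$GL_{10}(\Z[q])\subset GL_{20}(\Z)$. \qed

\begin{remarque}
The restriction to five strands enters through the compound events.
A word that creates unmarked holes occupies all five positions. The
table then lists every possible continuation, and at most two
unmarked holes are ever present. We have no proof of Theorem 1 for
$B_n$ with $n\geq6$.
\end{remarque}

\end{document}
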